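\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}

\newcommand{\dome}{\operatorname{Dome}}
\newcommand{\Mob}{\operatorname{Mob}}
\newcommand{\Ext}{\operatorname{Ext}}
\newcommand{\Lip}{\operatorname{Lip}}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}
\newcommand{\CC}{\mathbb C}
\newcommand{\R}{\mathbb R}
\newcommand{\DD}{\mathbb D}
\newcommand{\Half}{\mathbb H}
\newcommand{\Hp}{{\mathbb H}^2}
\newcommand{\Hs}{{\mathbb H}^3}
\def\eproof{$\Box$ \medskip}

\begin{document}

\title[The $K=2$ Problem for Convex Hulls and Lipschitz Maps]{The $K=2$ Problem for Convex Hulls and Lipschitz Maps}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
By Sullivan's convex hull theorem, a simply connected domain is $K$-quasiconformal to its dome for a universal $K$. Thurston's conjecture that $K=2$ is known to be false. A weaker form, due to Bishop, asks only for a $2$-quasiconformal map onto the disk that is Lipschitz, with no condition on its boundary values. We show that this also fails: there are a chord-arc domain and a constant $K_0>2$ such that no $K_0$-quasiconformal map of the domain onto the disk is Lipschitz. In the other direction, we prove the equivariant form of Sullivan's theorem with $K=7/2$, where the previous bound was $7.1695$. This follows from a sharp area theorem for bending laminations.
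\end{abstract}

\maketitle

\section{Introduction}

A simply connected domain in the sphere has two natural hyperbolic structures. One is analytic and comes from the Riemann map. The other is geometric and lives on the \emph{dome}, the boundary in hyperbolic three-space of the convex hull of the complement. Sullivan \cite{Sul} and Epstein-Marden \cite{EM} proved that the two differ by a quasiconformal map of universally bounded dilatation. For a hyperbolic 3-manifold with incompressible boundary, this bounds the Teichm\"uller distance between the conformal boundary and the boundary of the convex core.

The slit plane shows that the constant is at least $2$, and Thurston conjectured that it equals $2$. Bishop \cite{B1} found that Sullivan's theorem yields a quasiconformal map of the domain onto the disk which is also Lipschitz. Using Astala's area distortion theorem \cite{Ast}, he showed that such maps, with dilatation arbitrarily close to $2$, would prove Brennan's conjecture on the derivative of the Riemann map.

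Thurston's conjecture was disproved by Epstein-Marden-Markovic \cite{EMM} and Epstein-Markovic \cite{EMk}. Their examples concern one boundary correspondence, the one given by the dome, while Bishop's argument applies to any Lipschitz map. This left open Bishop's form of the problem (see \cite{B1,B5}): \emph{does every simply connected plane domain admit a Lipschitz map onto the disk with dilatation $2$, or arbitrarily close to $2$?} Brennan's conjecture itself has recently been proved by other means (\cite{OAI}, see also \cite{BIPS}), so it offers no obstruction.

Our main result is that the answer is no, even for a domain bounded by a chord-arc curve. The proof is a length-area argument based on one explicit conformal map, and uses no numerical computation.

We also cut the upper bound in Sullivan's theorem by more than half. The best previous bound, due to Bridgeman-Canary-Yarmola \cite{BCY}, rests on estimates for the bending along arcs of a fixed length, a quantity which Bridgeman-Tee \cite{BT} have since compared with the Schwarzian derivative. We use instead an integral inequality for the whole bending lamination, which plays the role of the area theorem for univalent functions.

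\section{Results}

Let $\Omega\subset\hat\CC$ be a simply connected domain whose complement has more than one point, and let $\Mob(\Omega)$ be the group of M\"obius transformations preserving it. We write $\dome(\Omega)$ for the boundary in $\Hs$ of the convex hull of $\hat\CC-\Omega$. By Thurston, its path metric is isometric to $\Hp$ and it is bent along a measured lamination $\beta$. We denote the unit disk by $\DD$ and the upper half-plane by $\Half$.

\begin{theorem}[Sullivan \cite{Sul}, Epstein-Marden \cite{EM}]
There is a constant $K$ such that every $\Omega$ admits a $K$-quasiconformal homeomorphism onto $\dome(\Omega)$ which commutes with $\Mob(\Omega)$ and extends continuously by the identity on $\partial\Omega$.
\label{thm:sullivan}
\end{theorem}

Let $K_{eq}$ be the best such constant, and $K_{dome}$ the best constant when equivariance is not required. The example of \cite{EMk} and a series of upper estimates, among them \cite{EM}, \cite{B3} and most recently \cite{BCY}, give
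$$2.1\leq K_{dome}\leq K_{eq}\leq 7.1695.$$

\begin{theorem}[Bishop \cite{B1,B2}]
If $K>K_{dome}$ then every simply connected $\Omega\subsetneq\CC$ admits a $K$-quasiconformal map onto $\DD$ which is Lipschitz for the Euclidean path metric of $\Omega$.
\end{theorem}

Equivalently, the Riemann map $\DD\to\Omega$ factors as a $K$-quasiconformal self-map of $\DD$ followed by a map whose stretch is bounded below. Let $K_{lip}$ be the infimum of the $K$ for which this conclusion holds. Then $2\leq K_{lip}\leq K_{dome}$, and Bishop's question is whether $K_{lip}=2$.

\begin{theorem}
There are constants $K_0>2$ and $0<\alpha<1$, and a bounded Jordan domain $\Omega$ with chord-arc boundary, such that no $K_0$-quasiconformal map of $\Omega$ onto $\DD$ is H\"older continuous with exponent $\alpha$. In particular $K_{lip}>2$.
\label{thm:main}
\end{theorem}

The last assertion follows as the path metric of a chord-arc domain is comparable to the Euclidean metric. Our upper bound is the following.

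\begin{theorem}
Theorem \ref{thm:sullivan} holds with $K=7/2$.
\label{thm:upper}
\end{theorem}

Together these give
$$2<K_{lip}\leq K_{dome}\leq K_{eq}\leq \frac72 .$$

To state the area theorem, identify the dome with $\Hp$ and regard $\beta$ as a measure on the space of geodesics. Let $\theta_x(\ell)\in(0,\pi/2]$ be half the angle that a geodesic $\ell$ subtends at $x\in\Hp$, so that $\cot\theta_x(\ell)=\sinh d(x,\ell)$.

\begin{theorem}
For every $\Omega$ and every $x\in\dome(\Omega)$,
$$\int\big(1-\theta_x(\ell)\cot\theta_x(\ell)\big)\,d\beta(\ell)\leq\pi .$$
\label{thm:area}
\end{theorem}

\noindent{\bf Sharpness:} The dome of a wedge of angle $\pi+b$ has a single bending line, of weight $b$. For $x$ on this line the integral equals $b$. Letting $b\to\pi$ shows that Theorem \ref{thm:area} is sharp. We do not determine $K_{lip}$, $K_{dome}$ or $K_{eq}$, and we make no attempt to estimate $K_0$.

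\medskip
\noindent{\bf The example:} We start with the slit plane, where dilatation $2$ is just enough, and grow side branches on the slit. We measure the cost of a branch by a Dirichlet integral. A single branch of optimal shape costs exactly what a $2$-quasiconformal map must pay for it in the half-plane. In the plane, however, one branch changes the scale along the opposite bank of the slit, and this makes a second branch there cheaper. In the half-plane the two banks are far apart and there is no such saving. The resulting deficit is then compounded by iteration. The scheme of taking a slit domain with several tips and iterating it at the tips comes from the work of Carleson-Makarov \cite{CM} on Brennan's conjecture, which also treats the extremal problem for two tips.

\section{Background}

\subsection{Domes, bending and the Thurston metric}

If $\hat\CC-\Omega$ is a circular arc, the dome is counted with two sides and scaling angles proves Theorem \ref{thm:sullivan} with $K=2$. This is also the case $b=\pi$ of the wedge above, and we exclude it from now on.

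Let $Y=\dome(\Omega)$, with area form $dA$. The \emph{nearest point retraction} $r:\Omega\to Y$ sends $z$ to the point where a growing horoball at $z$ first meets $Y$. The \emph{Thurston metric} $\rho_{Th}|dz|$ is the pointwise infimum of the hyperbolic metrics of the round disks in $\Omega$. We write $dA_{Th}$ for its area form. The domain is \emph{finitely bent} if $\beta$ has finitely many leaves. We use the following standard facts (see \cite{EM,EMM,KT,KP}).

\begin{itemize}
\item[(D1)] The map $r$ is proper, onto, and $1$-Lipschitz for the Thurston metric. It commutes with $\Mob(\Omega)$ and extends continuously by the identity on $\partial\Omega$.
\item[(D2)] If $\Omega$ is finitely bent, with leaves $\ell_i$ of weight $b_i$, then the Thurston metric is obtained from $Y$ by inserting Euclidean strips $\ell_i\times[0,b_i]$, and $r$ collapses these strips.
\item[(D3)] Every $\Omega$ is an increasing union of finitely bent simply connected domains $\Omega_n$. The domes can be identified with $\Hp$ so that $r_n\to r$ locally uniformly and $\beta_n\to\beta$ in the weak$^*$ topology.
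\item[(D4)] The map $r$ is a bounded distance from a quasiconformal homeomorphism $\Omega\to Y$ which commutes with $\Mob(\Omega)$.
\end{itemize}

We define
$$\mu=r_*(dA_{Th})-dA .$$
By (D1) this is a locally finite positive measure on $Y$, invariant under $\Mob(\Omega)$. In the finitely bent case it is the sum of the arc length measures on the $\ell_i$ with weights $b_i$.

\subsection{Extremal length and quasiconformal maps}

A \emph{metric} will mean a conformal metric $\rho|dz|$ with $\rho\geq0$ a Borel function.

Let $\gamma$ be an essential non-peripheral simple closed curve on a Riemann surface $X$ of finite type. By Jenkins and Strebel (see \cite{Str}) there is an integrable holomorphic quadratic differential $\phi$ whose closed trajectories sweep out an annulus of full measure homotopic to $\gamma$. The extremal length $\Ext_X(\gamma)$ equals the extremal length of this family of trajectories, and
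$$\Ext_X(\gamma)=\frac{L_\phi(\gamma)^2}{\int_X|\phi|},$$
where $L_\phi(\gamma)$ is the least $|\phi|^{1/2}$-length in the homotopy class. By Kerckhoff's formula (\cite{Ker}, see also \cite{GL}), the Teichm\"uller map between marked surfaces $X,X'$ has dilatation
$$\sup_\gamma\frac{\Ext_{X'}(\gamma)}{\Ext_X(\gamma)}.$$

We also need two facts about plane domains.

\begin{itemize}
\item[(Q1)] Let $h:U\to W$ be $K$-quasiconformal and $\rho$ a metric on $U$ of area $S$. Then $W$ has metrics, of area at most $KS$ plus an arbitrarily small error, in which every curve is at least as long as its preimage is in $\rho$. One takes $(\rho\circ h^{-1})\|Dh^{-1}\|$ and adds a metric of small area in which the exceptional curves of Fuglede's theorem have infinite length (see \cite[\S28]{Vai}).
\item[(Q2)] Normalize the modulus of a ring domain so that $\{1<|z|<R\}$ has modulus $\log R$. By Teichm\"uller's module theorem (see \cite{LV}), a ring separating $y,z_1$ from $z_2,\infty$ has modulus at most $\log\big(16(1+|z_2-y|/|z_1-y|)\big)$. Thus a ring of large modulus separating $y$ from $\infty$ contains a round annulus of large modulus centered at $y$.
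\end{itemize}

\section{Bounding bending by visual area}

A finitely bent domain is built from one round disk by attaching crescents, a decomposition used by Bishop in \cite{B4}. We prove the area theorem by adding up the visual areas of these crescents.

\medskip
{\bf Proof of Theorem \ref{thm:area}:}
The integrand is continuous and non-negative. By (D3) we may therefore assume that $\Omega$ is finitely bent, and by continuity that $x$ is interior to a face.

We use the hyperboloid model $\Hs\subset\R^{3,1}$. Points of $\hat\CC$ are represented by future null vectors $\xi$, and the visual metric from $x$ is $\langle d\xi,d\xi\rangle/\langle\xi,x\rangle^2$. A support plane of the convex hull is given by its outward unit normal $N$, and $\langle N,x\rangle\leq0$. These normals form a finite tree $\mathcal T$, with a vertex for each face and an edge of length $b_i$ for each leaf $\ell_i$. We root $\mathcal T$ at the normal $N_0$ of the face containing $x$. The disk $D_0=\{\langle\xi,N_0\rangle>0\}$ is a hemisphere.

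Parametrize the edge of $\ell_i$ by $N(s)$, $0\leq s\leq b_i$, moving away from the root. Then $\nu=N'$ is the unit normal to $\ell_i$ within the support plane, pointing away from the root, and $\nu'=-N$. Let $C_i$ be the crescent swept out by the arcs
$$A_i(s)=\{\xi\ |\ \langle\xi,N(s)\rangle=0,\ \langle\xi,\nu(s)\rangle>0\},\qquad 0<s<b_i .$$

We first show that all the arcs $A_i(s)$ are disjoint from each other and from $D_0$. Fix $\xi$ and consider $f(N)=\langle\xi,N\rangle$ on $\mathcal T$. At a positive local maximum $N$ we have $\langle\xi,\nu\rangle\leq0$ for every direction $\nu$ in $\mathcal T$ leaving $N$. Hence the foot of the perpendicular from $\xi$ to the support plane lies in the corresponding face or leaf. This foot is then $r(\xi)$, and $N$ points from it towards $\xi$. So $f$ has at most one positive local maximum, and $\{f>0\}$ is connected. If $\xi\in A_i(s)$ then $f$ changes from negative to positive at $N(s)$. It follows that $\{f>0\}$ lies entirely beyond $N(s)$, so $\xi\notin D_0$. Moreover $N(s)$ is the point of the closure of $\{f>0\}$ nearest the root, so $\xi$ determines $i$ and $s$. Therefore
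\begin{equation}
\sum_i\operatorname{Area}(C_i)\leq2\pi .
\label{eq:crescents}
\end{equation}

Now unroll the dome onto the plane of the root face, and let $\theta=\theta_x(\ell_i)$. The unrolled leaf cuts off an arc $\zeta(t)$, $|t|<\theta$, of $\partial D_0$, parametrized by visual length and normalized by $\langle\zeta,x\rangle=-1$. Let $M_s$ be the product of the rotations about the leaves met along the path in $\mathcal T$ from $N_0$ to $N(s)$. Then $\xi(s,t)=M_s\zeta(t)$ parametrizes $C_i$. The vector $\partial_t\xi$ has unit length and is orthogonal to $N$, while
$$\partial_s\xi=-\langle\xi,\nu\rangle N,\qquad \langle\xi,\nu\rangle=\frac{\cos t-\cos\theta}{\sin\theta}.$$
The second formula is computed in the unrolled plane, as $M_s$ preserves inner products. We obtain
$$\partial_s\big(-\langle\xi,x\rangle\big)=\langle\xi,\nu\rangle\langle N,x\rangle\leq0 .$$
The same holds on each earlier edge of the path, because $\zeta(t)$ lies beyond each earlier leaf. Thus $0<-\langle\xi,x\rangle\leq1$, and
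$$\operatorname{Area}(C_i)=\int_0^{b_i}\!\!\int_{-\theta}^{\theta}\frac{\langle\xi,\nu\rangle}{\langle\xi,x\rangle^2}\,dt\,ds\geq 2b_i(1-\theta\cot\theta).$$
The theorem now follows from \eqref{eq:crescents}.
\eproof

Let $\Delta$ be the Laplacian of $\Hp$ and $G>0$ the Green's function of $2-\Delta$. Note that $\int G(x,\cdot)\,dA=1/2$.

\begin{corollary}
The potential $u(x)=\int G(x,y)\,d\mu(y)$ satisfies $u\leq1$ on $Y$.
\label{cor:potential}
\end{corollary}

{\bf Proof:}
The integral of $G(x,\cdot)$ over a geodesic $\ell$ is a function $k$ of $d=d(x,\ell)$. It is the bounded solution of
$$k''+\tanh(d)k'=2k,\qquad k'(0)=-\tfrac12 .$$
With $\cot\theta=\sinh d$ we have $\theta'=-1/\cosh d$, and differentiating shows that $k=(1-\theta\cot\theta)/\pi$. So for finitely bent domains the corollary is Theorem \ref{thm:area}.

In general the claim reads $\int_\Omega G(x,r(z))\,dA_{Th}(z)\leq3/2$. The Thurston metric of $\Omega_n$ is at least that of $\Omega$, so this follows from (D3) and Fatou's lemma.
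\eproof

\section{Bending bound on Teichm\"uller distance}

For a quadratic differential $\phi$ on a hyperbolic surface we write $\|\phi\|=|\phi|/dA$ for the pointwise norm.

\begin{lemma}
Let $\Gamma\subset\Mob(\Omega)$ be discrete and torsion free, and let $\phi$ be an integrable holomorphic quadratic differential on $Y/\Gamma$. Then
$$\int_{\Omega/\Gamma}\|\phi\|\circ r\ dA_{Th}\leq\frac72\int_{Y/\Gamma}|\phi| .$$
\label{lemma:mass}
\end{lemma}

{\bf Proof:}
We may assume that $\mu$ and $\phi$ are non-zero. The function $u$ is $\Gamma$-invariant and $(2-\Delta)u=\mu$. Convolving with smooth radial approximations to the identity gives smooth invariant functions with $0<u_n\leq1$ and $(2-\Delta)u_n=\mu_n\geq0$, where $\mu_n\,dA\to\mu$.

We use the classical passage from a positive solution to a Hardy inequality. If $f$ is a continuous, compactly supported $W^{1,2}$ function on $Y/\Gamma$, then
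$$\int f^2\mu_n\leq\int\frac{f^2}{u_n}(2-\Delta)u_n=\int\left(2f^2+|\nabla f|^2-\Big|\nabla f-\frac{f\nabla u_n}{u_n}\Big|^2\right).$$
In the limit,
\begin{equation}
\int f^2\,d\mu\leq\int\big(2f^2+|\nabla f|^2\big)\,dA .
\label{eq:hardy}
\end{equation}

Let $\varphi=\|\phi\|^{1/2}$, which is continuous, in $L^2$, and locally in $W^{1,2}$. Away from the zeros of $\phi$ we have $\Delta\log\|\phi\|=-2$, and so
$$\Delta(\varphi^2)=4|\nabla\varphi|^2-2\varphi^2 .$$
This holds as distributions across the zeros, since $\varphi^2$ is locally Lipschitz. As $Y/\Gamma$ is complete, there are compactly supported cutoffs $\chi_n\uparrow1$ with $|\nabla\chi_n|\leq1/n$. Integrating against $\chi_n^2$ gives
$$\int\chi_n^2\big(4|\nabla\varphi|^2-2\varphi^2\big)=-4\int\chi_n\varphi\,\nabla\chi_n\cdot\nabla\varphi .$$
By Cauchy-Schwarz it follows that $\nabla\varphi\in L^2$ and $\int|\nabla\varphi|^2=\frac12\int\varphi^2$. Applying \eqref{eq:hardy} to $\chi_n\varphi$ we get $\int\|\phi\|\,d\mu\leq\frac52\int|\phi|$. As $r_*(dA_{Th})=dA+\mu$, the lemma follows.
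\eproof

We now compare extremal lengths. Test metrics built from the Thurston metric are familiar in the study of grafting (see \cite{Tan}).

\medskip
{\bf Proof of Theorem \ref{thm:upper}:}
Give $\Omega$ its hyperbolic metric. By (D4), $r$ extends to a homeomorphism $\partial r$ between the circles at infinity of $\Omega$ and $Y$. A quasiconformal map with boundary values $\partial r$ is a bounded distance from $r$, and so extends by the identity on $\partial\Omega$. Let $\mathcal F$ be the compact family of $7/2$-quasiconformal maps with these boundary values. We need an element of $\mathcal F$ commuting with $\Mob(\Omega)$.

First let $\Gamma\subset\Mob(\Omega)$ be finitely generated, discrete and torsion free, possibly trivial. Choose a finite set $Z$ in the ideal boundary of $\Omega/\Gamma$, with at least three points on each component. Let $X$ be the double of $\Omega/\Gamma$ punctured along $Z$, and $X'$ the double of $Y/\Gamma$ punctured along $\partial r(Z)$. If there is no ideal boundary we do not double. Then $r$ induces a map $\hat r:X\to X'$, which by (D4) is homotopic to a quasiconformal homeomorphism.

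Given $\gamma$, let $\phi$ be its Jenkins-Strebel differential on $X'$. On each half of $X$ take the metric $\rho=(\|\phi\|^{1/2}\circ r)\rho_{Th}$, where the norm refers to the hyperbolic metric of $Y/\Gamma$. By Lemma \ref{lemma:mass}, its area is at most $\frac72\int_{X'}|\phi|$. The Jenkins-Strebel trajectories of $\gamma$ on $X$ are analytic, so all but finitely many meet the seam of the double in a finite set. By (D1), the $\rho$-length of such a trajectory is at least the $|\phi|^{1/2}$-length of its image under $\hat r$, which is at least $L_\phi(\gamma)$. Hence
$$\Ext_X(\gamma)\geq\frac{L_\phi(\gamma)^2}{\frac72\int_{X'}|\phi|}=\frac27\Ext_{X'}(\gamma).$$
By Kerckhoff's formula the Teichm\"uller map $X\to X'$ is $7/2$-quasiconformal. By uniqueness it commutes with the reflections of the doubles. It therefore gives a $\Gamma$-equivariant map $\Omega\to Y$ which agrees with $\partial r$ on the limit set and on the lifts of $Z$. Letting $Z$ increase to a dense set, we obtain in the limit a $\Gamma$-equivariant element of $\mathcal F$.

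If $\Gamma$ is finitely generated and discrete but has torsion, we apply this to a torsion free normal subgroup of finite index, choosing $Z$ invariant under $\Gamma$. By uniqueness the Teichm\"uller maps are then $\Gamma$-equivariant. By compactness of $\mathcal F$, the conclusion extends to the closure of any increasing union of finitely generated discrete groups. This covers all discrete groups, as well as a hyperbolic one-parameter group and its extension of index two.

Any other closed subgroup of ${\rm PSL}(2,\R)$ contains an elliptic or parabolic one-parameter group. If $\Mob(\Omega)$ contains such a group, then equivariance forces $\partial r$ to be M\"obius, and we take its conformal extension.
\eproof

\section{A slit domain with three tips}

We turn to Theorem \ref{thm:main}. A system of \emph{weights} consists of positive numbers with $w_0^2+w_1^2+w_2^2=1$. Consider a domain with four distinguished boundary arcs $S_1,\ldots,S_4$, in cyclic order, called \emph{sides}. A metric on it is \emph{admissible} if each arc in the domain joining two different sides has length at least
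$$2\pi w_1\ \mbox{ for } S_1,S_2,\qquad 2\pi w_0\ \mbox{ for } S_2,S_3,\qquad 2\pi w_2\ \mbox{ for } S_3,S_4,$$
and at least $2\pi$ for the other three pairs.

We compare two kinds of domain. The first is $\CC-T$, where $T\subset\hat\CC$ is a piecewise smooth tree whose endpoints, in cyclic order, are $\infty,p_1,p_0,p_2$. The sides are the four arcs of prime ends between these points, with $S_1$ running from $\infty$ to $p_1$.

The second is a \emph{half-plane region}
$$W=\{z\in\Half\ |\ |z-y_0|<t,\ \ |z-y_j|>t_j\mbox{ for }j=0,1,2\},$$
where the $y_j$ are real and $y_0$ lies between $y_1$ and $y_2$. Its sides are its four real segments, with $S_1,S_2$ on either side of $y_1$ and $S_3,S_4$ on either side of $y_2$. We call $W$ \emph{$\delta$-separated} if $t_j\leq\delta|y_j-y_k|$ and $|y_j-y_k|\leq\delta t$ for all $j\neq k$.

\begin{theorem}
There are weights, a tree $T$ with $p_0=0$, an admissible metric $\rho$ on $\CC-T$, and constants $M\in\R$ and $a_0,\delta,\kappa>0$, with the following properties.
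\begin{enumerate}
\item The disks $B_j=\{|z-p_j|\leq a_0\}$ are disjoint and lie in $\{|z|<1/a_0\}$. In $B_j$ the tree is a radius and $\rho=w_j/|z-p_j|$. In $\{|z|\geq1/a_0\}$ the tree is the positive real axis and $\rho=1/|z|$. Elsewhere $\rho$ is bounded.
\item For $t\geq1/a_0$ and $t_j\leq a_0$, the $\rho$-area of $\{|z|<t,\ |z-p_j|>t_j\mbox{ for all }j\}$ is
$$2\pi\Big(\log t-\sum_j w_j^2\log t_j+M\Big).$$
\item Every admissible metric on a $\delta$-separated half-plane region has area at least
$$4\pi\Big(\log t-\sum_j w_j^2\log t_j+M+\kappa\Big).$$
\end{enumerate}
\label{thm:tree}
\end{theorem}

The ratio of $4\pi$ to $2\pi$ accounts for dilatation $2$, and $\kappa$ is the deficit. Throughout we write
$$c=\log2-\frac32,\qquad M_0=\sum_{j=1,2}w_j^2(\log w_j+c).$$

{\bf Proof:}
Lemma \ref{lemma:tree} below gives, for a fixed $\kappa_0>0$ and all small $\epsilon$, a tree and a metric satisfying (1) and (2) with $w_2\leq w_1=\epsilon$ and $M\leq M_0-\kappa_0\epsilon^2$. Lemma \ref{lemma:half} gives (3) with $M_0-C\epsilon^3$ in place of $M+\kappa$. We fix $\epsilon$ small and let $\kappa=\kappa_0\epsilon^2-C\epsilon^3>0$.
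\eproof

\subsection{The model branch}

On $\CC-[-i,i]$ let $s=\sqrt{z^2+1}$, with $s\sim z$ at infinity, and define
$$P(z)=s+\frac12\log\frac{s-1}{s+1}.$$
Then $P$ commutes with the reflections in both axes, and
$$P'(z)=\sqrt{1+z^{-2}},\qquad P(z)=z-\frac1{2z}+O(|z|^{-3}).$$
Following the boundary values, we see that $P$ maps the first quadrant conformally onto the union of the first quadrant and the half-strip $\{\Re z\leq0,\ 0<\Im z<\pi/2\}$. The segment $(0,i]$ goes to the upper edge of the half-strip. Let $D$ be the Jordan domain, symmetric in both axes, whose part in the first quadrant is the preimage of the open half-strip. By reflection:
\begin{itemize}
\item $P$ maps $\CC-\overline D$ conformally onto $\CC-[-i\pi/2,i\pi/2]$;
\item $e^P=ze^s/(1+s)$ extends from the right half of $D$ to a conformal map $\xi:D\to\DD$, with $\xi(0)=0$ and $\xi'(0)=e/2$.
\end{itemize}

Fix a smooth cutoff $\chi$, equal to $1$ on $[0,1]$ and to $0$ on $[2,\infty)$. For $R$ large let
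$$P_R(z)=z+\chi(|z|/R)(P(z)-z).$$
On $|z|\geq R$ its derivative is within $O(R^{-2})$ of the identity, so it is still a diffeomorphism of $\CC-\overline D$ onto $\CC-[-i\pi/2,i\pi/2]$. Let $U_R$ be the Lipschitz function equal to $\Re P_R$ outside $D$ and to $0$ on $D$. Let $V_R=\Im P_R$. This extends to a locally Lipschitz function on $\CC-\{0\}$, and
\begin{equation}
V_R+\pi/2=|\arg(i\xi)|\quad\mbox{on }D-\{0\}.
\label{eq:tip}
\end{equation}

\begin{lemma}
As $R\to\infty$,
\begin{align*}
\int_\CC\big(|\nabla U_R|^2-1\big)&=\pi+O(R^{-2}),\\
\lim_{t\to0}\left(\int_{|z|>t}\big(|\nabla V_R|^2-1\big)-2\pi\log\frac1t\right)&=2\pi c+O(R^{-2}).
\end{align*}
\label{lemma:energy}
\end{lemma}

{\bf Proof:}
Let $J$ be the Jacobian of $P_R$ outside $D$, and $0$ on $D$. As $P_R$ is the identity near infinity and its image has full measure, $\int(J-1)=0$. Outside $D$ we have $|\nabla U_R|^2=|\nabla V_R|^2=J$, except on the annulus $R<|z|<2R$. There
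$$|\nabla U_R|^2-J=2\Re\,\partial_{\bar z}P_R+O(R^{-4}),\qquad |\nabla V_R|^2-J=-2\Re\,\partial_{\bar z}P_R+O(R^{-4}).$$
By Stokes' theorem,
$$\int_{R<|z|<2R}\partial_{\bar z}P_R=-\frac1{2i}\oint_{|z|=R}(P(z)-z)\,dz=\frac\pi2 .$$
This proves the first formula. For the second, by \eqref{eq:tip} the energy of $V_R$ on $D\cap\{|z|>t\}$ is $2\pi\log(2/(et))+o(1)$, and $2\pi\log(2/e)-\pi=2\pi c$.
\eproof

\subsection{Lower bound in the half-plane}

\begin{lemma}
There is a constant $C$ such that, if $w_2\leq w_1=\epsilon$ is small, then for some $\delta>0$ every admissible metric on a $\delta$-separated half-plane region has area at least
$$4\pi\Big(\log t-\sum_j w_j^2\log t_j+M_0-C\epsilon^3\Big).$$
\label{lemma:half}
\end{lemma}

{\bf Proof:}
We may assume $y_2<y_0=0<y_1$. We work in the coordinate $\zeta=\log z$, and write the metric as $\rho|d\zeta|$. Let $X_j=\log|y_j|$ for $j=1,2$. The region becomes the rectangle
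$$Q=(\log t_0,\log t)\times(0,\pi)$$
with two small notches removed, centered at $\zeta_1=X_1$ and $\zeta_2=X_2+i\pi$. The notch at $\zeta_j$ lies within distance $(1+O(\delta))t_j/|y_j|$ of $\zeta_j$, so for $\delta$ small it lies in $D_j=\zeta_j+w_jD$.

Let $R=\epsilon^{-1/2}$. The half-disks $|\zeta-\zeta_j|<2Rw_j$ in $Q$ have radius at most $2\sqrt\epsilon$. They are centered on opposite edges of $Q$, so they are disjoint whatever the values of $X_1,X_2$. Define
$$\Theta(\zeta)=X_j+w_jU_R\left(\frac{\zeta-\zeta_j}{w_j}\right)$$
on these half-disks, and $\Theta=\Re\zeta$ on the rest of $Q$. Let $X_*=\min(X_1,X_2)$, and put $m(s)=w_0$ for $s<X_*$ and $m(s)=1$ for $s\geq X_*$.

For $s\in(\log t_0,\log t)$ different from $X_1,X_2$, the level set $\Theta=s$ is an arc joining the horizontal edges of $Q$ and avoiding $D_1\cup D_2$. On the edge containing $\zeta_j$, it ends to the right of $\zeta_j$ exactly when $s>X_j$. By admissibility its length is at least $2\pi m(s)$. Let
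$$I=\int_{\log t_0}^{\log t}m(s)^2ds=\log t-w_0^2\log t_0-(w_1^2+w_2^2)X_* .$$
The coarea formula gives $\int\rho\,m(\Theta)|\nabla\Theta|\geq2\pi I$. The half-disks have area $O(\epsilon)$, and $m^2=1+O(\epsilon^2)$. So by Lemma \ref{lemma:energy} and the symmetry of $U_R$,
$$\int_Q m(\Theta)^2|\nabla\Theta|^2=\pi I+\frac\pi2(w_1^2+w_2^2)+O(\epsilon^3).$$
Since $\rho^2\geq4\rho\,m(\Theta)|\nabla\Theta|-4m(\Theta)^2|\nabla\Theta|^2$, the area outside $D_1\cup D_2$ is at least
$$4\pi I-2\pi(w_1^2+w_2^2)-O(\epsilon^3).$$

In $D_j$ we use the coordinate $\xi((\zeta-\zeta_j)/w_j)$. The concentric half-circles which avoid the notch have length at least $2\pi w_j$. By Cauchy-Schwarz, the area in $D_j$ is at least
$$4\pi w_j^2\log\frac{2w_j|y_j|}{e\,t_j}-o(1),$$
where the error tends to $0$ with $\delta$. We choose $\delta$ to make it less than $\epsilon^3$. Adding the three areas and using $X_j\geq X_*$ proves the lemma.
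\eproof

\subsection{Two branches on opposite banks}

\begin{lemma}
There are $\kappa_0>0$ and $0<\tau<1$ such that, for all small $\epsilon$, the weights with $w_1=\epsilon$ and $w_2=\tau\epsilon$ admit a tree with $p_0=0$ and an admissible metric satisfying (1) and (2) of Theorem \ref{thm:tree}, with $M\leq M_0-\kappa_0\epsilon^2$.
\label{lemma:tree}
\end{lemma}

{\bf Proof:}

{\bf Step 1, the local picture:}
Let $H_R(z)=V_R(z-i\pi/2)+\pi/2$. It equals $\Im z$ for $|z|\geq3R$. Its zero set consists of a curve, which agrees with $\R$ near infinity, and a branch on the upper side of this curve with tip $q_1=i\pi/2$. Off the zero set, $H_R$ is positive above the curve and negative below it. On the imaginary axis above $q_1$ we have $H_R\geq\pi$.

Choose $q\notin\overline D$ with $\Im P(q)=-\pi/2$ and $\Re P(q)$ large. Then $\Re q>|\Im q|$, and so
\begin{equation}
|P'(q)|^2=|1+q^{-2}|\geq1+\Re(q^{-2})>1 .
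\label{eq:gain}
\end{equation}
For $R'$ large let $Z(z)=P_{R'}(z-i\pi/2)-P(q)$, defined for $z-i\pi/2\notin\overline D$. We have $H_{R'}=\Im Z$, and on $\{|Z|<1\}$ the coordinate $Z$ is conformal and independent of $R'$. Put $\tau=1/(4R)$ and define
$$H=-\tau H_R(-Z/\tau)\ \mbox{ on }\{|Z|<1\},\qquad H=H_{R'}\ \mbox{ elsewhere}.$$
The two formulas agree for $3/4\leq|Z|<1$. The zero set of $H$ has a second branch, on the lower side, whose tip $q_2$ is given by $Z=-i\pi\tau/2$. On the curve $\Re Z=0$ below $q_2$ we have $H\leq-\pi\tau$.

Remove disks of radius $t$ about $q_1$ and $q_2$. In the coordinate $Z$, the second disk has radius $|Z'(q_2)|t$ to first order. By Lemma \ref{lemma:energy} and conformal invariance of the Dirichlet integral, as $t\to0$,
\begin{align*}
\frac1{2\pi}\int\big(|\nabla H|^2-1\big)={}&\Big(\log\frac1t+c\Big)+\tau^2\Big(\log\frac\tau t+c\Big)\\
&-\tau^2\Big(\log|Z'(q_2)|+O(R^{-2})\Big)+O(R'^{-2})+o(1).
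\end{align*}
As $R\to\infty$ we have $Z'(q_2)\to P'(q)$. By \eqref{eq:gain} we can fix first $R$, and then $R'$, so that the limit of the second line is a negative number $-2\kappa_0$.

{\bf Step 2, the tree and the metric:}
Using the principal logarithm, let $\sigma_0(z)=\epsilon H(\epsilon^{-1}\log z)$. This equals $\arg z$ outside an $O(\epsilon)$-neighborhood of $1$. Let $T$ be the closure of its zero set in $\hat\CC$. It is a tree with endpoints $\infty$, $p_0=0$ and $p_j=e^{\epsilon q_j}$ for $j=1,2$.

Put $\sigma=\sigma_0$ where $\sigma_0>0$, and $\sigma=\sigma_0+2\pi$ where $\sigma_0<0$. Then $\sigma$ is locally Lipschitz on $\CC-T$, with boundary value $0$ on $S_1\cup S_2$ and $2\pi$ on $S_3\cup S_4$. Let $\Lip\sigma$ be its pointwise Lipschitz constant, which equals $|\nabla\sigma|$ almost everywhere, and define
$$\rho=\Lip\sigma\ \mbox{ for }\log|z|\geq-\sqrt\epsilon,\qquad \rho=w_0\Lip\sigma=\frac{w_0}{|z|}\ \mbox{ for }\log|z|<-\sqrt\epsilon .$$
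We rescale the formula of Step 1. The annulus $-\sqrt\epsilon<\log|z|<0$ contributes an extra $2\pi(1-w_0^2)\sqrt\epsilon$ to the area, and $|p_j|=1+O(\epsilon)$ for $j=1,2$. Hence the area formula (2) holds up to an error which vanishes as $t\to\infty$ and $t_j\to0$, with
$$M=M_0-2\kappa_0\epsilon^2+O(\epsilon^{5/2}).$$

{\bf Step 3, admissibility:}
Along an arc from $S_1\cup S_2$ to $S_3\cup S_4$ the variation of $\sigma$ is at least $2\pi$. An arc from $S_1$ to $S_2$ meets the crosscut which follows the unit circle from $p_1$ to $-1$ and then the negative axis to $0$. There $\sigma\geq\pi w_1$, so the variation is at least $2\pi w_1$. In the same way, the image of the curve $\Re Z=0$ below $q_2$ leads from $p_2$ to the negative axis, and on it $\sigma\leq2\pi-\pi w_2$. So the variation along an arc from $S_3$ to $S_4$ is at least $2\pi w_2$.

As $\rho\geq w_0\Lip\sigma$, this settles the pair $S_2,S_3$. It also settles all arcs which stay in $\log|z|\geq-\sqrt\epsilon$. Any other arc has an endpoint on $S_1$ or $S_4$, where $\log|z|\geq-O(\epsilon)$. It therefore crosses the annulus $-\sqrt\epsilon<\log|z|<-\sqrt\epsilon/2$, in which $\sigma=\arg z$ and $\rho=1/|z|$. Its length is thus at least $\sqrt\epsilon/2>2\pi\epsilon$. If it joins $S_1\cup S_2$ to $S_3\cup S_4$, then by Minkowski's inequality its length is at least
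$$w_0\sqrt{4\pi^2+\epsilon/4}.$$
This exceeds $2\pi$ for $\epsilon$ small, as $w_0=1-O(\epsilon^2)$.

{\bf Step 4, straightening the tips:}
By \eqref{eq:tip}, for $j=1,2$ there is a conformal coordinate $\xi_j$ near $p_j$, with $\xi_j(p_j)=0$ and $\xi_j'(p_j)=1$, in which $T$ is a radius and $\rho=w_j|\xi_j'/\xi_j|$. For $d$ small let
$$\Phi(z)=z+\sum_{j=1,2}\chi(|z-p_j|/d)\big(p_j+\xi_j(z)-z\big).$$
This is a diffeomorphism with derivative within $O(d)$ of the identity. It is conformal off the annuli $d\leq|z-p_j|\leq2d$, whose $\rho$-area is bounded independently of $d$. Replace $T$ by $\Phi(T)$ and $\rho$ by $(\rho\circ\Phi^{-1})\|D\Phi^{-1}\|$. The new metric is admissible, and $M$ changes by $O(d)$. Now (1) holds for some $a_0$, and this makes the formula in (2) exact. For $\epsilon$, and then $d$, small we have $M\leq M_0-\kappa_0\epsilon^2$.
\eproof

\section{Lipschitz maps to the disk}

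We now place a small copy of the tree at each of its tips, and repeat.

\medskip
{\bf Proof of Theorem \ref{thm:main}:}
Fix the data of Theorem \ref{thm:tree}. We will choose, in this order, an absolute constant $A>1$, a small scale $a$, constants $2<K_0<K_1<3$, and a small angle $\eta$.

{\bf Step 1, the domain:}
Thicken $T$ to a closed Jordan region $T_\eta$ bounded by four polygonal arcs, one along each side. We do this so that, in each $B_j$ and in $\{|z|\geq1/a_0\}$, the set $T_\eta$ is the sector of half-angle $\eta$ about $T$. We also require that each point of these arcs can be joined in $\CC-T$ to the corresponding side of $T$ by a path whose Euclidean length tends to $0$ with $\eta$, uniformly on bounded sets.

For $j=0,1,2$ let $\psi_j$ be the orientation preserving similarity of ratio $a^2$ which sends $0$ to $p_j$ and the positive real axis to the ray containing $T\cap B_j$. Let $E_0=T_\eta$, and let $E_{n+1}$ agree with $\psi_j(E_n)$ in each $B_j$ and with $T_\eta$ elsewhere. As the sectors match, this changes $T_\eta$ only within distance $a^2/a_0$ of the $p_j$. For $a$ small, the changes at successive stages take place in nested families of disjoint disks with radii tending to zero. Thus the $E_n$ converge to a closed Jordan region $E$, which agrees with $\psi_j(E)$ in $B_j$. Let $\Omega=\CC-E$.

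The curve $\partial E$ has locally finite length once $3a^2<1$. If two of its points lie in the same $B_j$, then applying $\psi_j^{-1}$ does not change the ratio of arc to chord. After finitely many such steps they do not lie in the same $B_j$. They are then either a definite distance apart, or both in the polygonal part of the curve outside the disks $|z-p_j|<a_0/2$. As the curve is a pair of distinct rays near infinity, the ratio is bounded in both cases. So $\partial E$ is a chord-arc curve.

For a word $v=j_1\ldots j_n$ in the letters $0,1,2$, let $\psi_v=\psi_{j_1}\circ\cdots\circ\psi_{j_n}$. Then $\psi_v(0)\in\partial\Omega$, and by induction $\psi_v^{-1}(\Omega)$ agrees with $\Omega$ in $\{|z|<a_0/a^2\}$.

{\bf Step 2, the half-plane regions:}
Let $g:\Omega\to\Half$ be $K_0$-quasiconformal. It extends to a homeomorphism of the closures, and we assume $g(\infty)=\infty$. Let $g_v=g\circ\psi_v$ and $y_v=g_v(0)$. Then $y_{vj}=g_v(p_j)$, and in particular $y_{v0}=y_v$.

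Consider an annulus of modulus $L$ in $\{|z|<a_0/a^2\}$, centered at some $p_j$, which meets $\Omega$ in an annular sector. The sector has opening less than $2\pi$. So its image under $g_v$, doubled across $\R$, is a ring of modulus at least $L/(2K_0)\geq L/6$ separating $y_{vj}$ from $\infty$. We apply this to
$$N=\left\{\frac1{Aa}<|z|<\frac Aa\right\}.$$
By (Q2) we can fix $A$ so that, for all small $a$, the set $g_v(N\cap\Omega)$ contains a half-circle $C_v$ centered at $y_v$. Let $t_v$ be its radius. We also apply it to the annuli $\{Aa<|z-p_j|<a_0\}$ and $\{1/a_0<|z|<1/(Aa)\}$, whose moduli tend to infinity as $a\to0$. By (Q2) we can fix $a$ so that $C_v,C_{v0},C_{v1},C_{v2}$ bound a $\delta$-separated half-plane region $W_v$. These choices do not depend on $v$, $g$, $K_0$ or $\eta$.

The arc $g_v^{-1}(C_v)$ divides $N\cap\Omega$ into two parts. Let $s_v$ be the area of the inner part in the metric $|dz|/|z|$, so that
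\begin{equation}
0\leq s_v\leq4\pi\log A .
\label{eq:neck}
\end{equation}
The region $g_v^{-1}(W_v)$ is obtained from
$$\Omega\cap\{|z|\leq 1/(Aa),\ |z-p_j|>a/A\mbox{ for all }j\}$$
by adding the inner part of $N\cap\Omega$ and removing the inner part of each $\psi_j(N)\cap\Omega$. Put $\Lambda=\log a^{-2}$. By (1) and (2) of Theorem \ref{thm:tree}, the $\rho$-area of $g_v^{-1}(W_v)$ is at most
\begin{equation}
2\pi(\Lambda+M)+s_v-\sum_jw_j^2s_{vj}.
\label{eq:piece}
\end{equation}

{\bf Step 3, the gain at each generation:}
We may assume $a$ is so small that $\Lambda>|M|+\kappa$. Choose $2<K_0<K_1<3$ with
\begin{equation}
(K_1/2-1)(\Lambda+M)\leq\kappa/2 .
\label{eq:choice}
\end{equation}
Each region $g_v^{-1}(W_v)$ lies in the fixed compact set $\{|z|\leq A/a,\ |z-p_j|\geq a/A\}$. Near this set $\rho$ is bounded and $E$ agrees with $T_\eta$. So an arc joining two sides of the region extends to an arc joining the corresponding sides of $\CC-T$, with an added $\rho$-length that tends to $0$ with $\eta$, uniformly in $v$ and $g$. We fix $\eta$ so that $\sqrt{K_1/K_0}\,\rho$ is admissible on all these regions.

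We transport this metric to $W_v$ by (Q1). Then Theorem \ref{thm:tree}(3) and \eqref{eq:piece} give
$$4\pi\Big(\log t_v-\sum_jw_j^2\log t_{vj}+M+\kappa\Big)\leq K_1\Big(2\pi(\Lambda+M)+s_v-\sum_jw_j^2s_{vj}\Big).$$
Let $\lambda_v=\log t_v-K_1s_v/(4\pi)$. By \eqref{eq:choice},
$$\sum_jw_j^2\lambda_{vj}\geq\lambda_v-\Lambda+\kappa/2 .$$
As $\sum w_j^2=1$, some $j$ has $\lambda_{vj}\geq\lambda_v-\Lambda+\kappa/2$. By induction and \eqref{eq:neck}, there are a constant $c_g>0$ and words $v$ of every length $n$ with
$$t_v\geq c_g\,e^{-n(\Lambda-\kappa/2)}.$$
For such a word, any $z\in g^{-1}(C_v)$ satisfies
$$|z-\psi_v(0)|\leq\frac Aa\,e^{-n\Lambda},\qquad |g(z)-g(\psi_v(0))|=t_v .$$
Let $\alpha=1-\kappa/(4\Lambda)$. The points $\psi_v(0)$ lie in $\{|z|<1/a_0\}$, and letting $n\to\infty$ shows that $g$ is not $\alpha$-H\"older on $\Omega\cap\{|z|<2/a_0\}$.

Finally, apply a M\"obius transformation with pole in the interior of $E$. It takes $\Omega$ to a bounded chord-arc domain $\Omega'$ and is bi-Lipschitz on bounded subsets of $\overline\Omega$. Any $K_0$-quasiconformal map $\Omega'\to\DD$ gives a map $g$ as above, after composing with this transformation and with a M\"obius map $\DD\to\Half$. The latter is bi-Lipschitz away from its pole, so the map $\Omega'\to\DD$ is not $\alpha$-H\"older.
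\eproof

\end{document}
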